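\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\TN}{\mathcal{T}^N}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EN}{\mathcal{E}}
\newcommand{\D}{{\rm d}}
\newcommand{\dt}{\,{\rm d}t}
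\newcommand{\dy}{\,{\rm d}y}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Del}{\Delta_x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On global well-posedness of the compressible Euler system\\ subject to rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the isentropic Euler system on the two- or three-dimensional torus, advected by an incompressible Kraichnan field. If the H\"older exponent of the field is below a threshold depending only on the dimension and the adiabatic exponent $\gamma$, then the initial value problem is globally well posed, almost surely, for all bounded initial data with density bounded away from zero. The intensity of the noise is arbitrary and unrelated to the size of the data. The solution is strong in the probabilistic sense, stays bounded and free of vacuum on every finite time interval, and is unique among all bounded weak solutions. It satisfies the local energy inequality and is the limit of vanishing artificial viscosity. The result covers every $\gamma\ge1$ in two dimensions and $1\le\gamma<3$ in three dimensions.
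\end{abstract}

\section{Introduction}

In more than one space dimension, no class of solutions is known in which the Euler system of gas dynamics is globally well posed for large data. Smooth solutions form shocks and may even implode, with density and velocity becoming unbounded, see Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Bounded weak solutions are not unique, even under the local energy inequality, see De Lellis and Sz\'ekelyhidi \cite{DS} and Chiodaroli, De Lellis and Kreml \cite{CDK}. The data that give rise to infinitely many global admissible solutions are in fact dense, see Chen, Vasseur and Yu \cite{CVY} and Boutros and Markfelder \cite{BM}.

One may hope that a random perturbation repairs these defects, as it does for the linear transport equation \cite{FGP}. Breit, Feireisl and Hofmanov\'a \cite{BFH} examined this possibility for two types of random volume force. Their answer is negative: from any smooth datum with positive density there emanate, up to a stopping time, infinitely many bounded weak solutions adapted to the noise. Ill-posedness was later shown for the full Euler system with a multiplicative force \cite{CFF}, and for the incompressible Euler system with smooth transport noise \cite{HLP}.

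We show that the answer is positive for a \emph{rough transport} noise. The system reads
\begin{align}
\D\vr+\Div(\vr u)\dt+\sum_i\sigma_i\cdot\Grad\vr\circ\D\beta_i&=0,\label{i1}\\
\D(\vr u)+\Div(\vr u\otimes u)\dt+\Grad\vr^\gamma\dt+\sum_i(\sigma_i\cdot\Grad)(\vr u)\circ\D\beta_i&=0,\label{i2}
\end{align}
on $\TN=\R^N/\Z^N$, $N=2,3$. The $\beta_i$ are independent Wiener processes, and $\sum_i\sigma_i\beta_i$ is the incompressible random field of Kraichnan \cite{Kr}, with covariance
\begin{equation}\label{i3}
\sum_i\sigma_i(x+y)\otimes\sigma_i(x)=\Q(y)=\lambda\sum_{k\in\Z^N\setminus\{0\}}\frac{\cos(2\pi k\cdot y)}{|k|^{N+2\alpha}}\Big(\I-\frac{k\otimes k}{|k|^2}\Big).
\end{equation}
Here $\lambda>0$ is the intensity, and the field is H\"older continuous in space with any exponent below $\alpha\in(0,1)$. This noise conserves mass, momentum and, formally, energy. Transport noise was considered for the compressible Navier--Stokes system in \cite{BFHZ}. For the compressible Euler system with transport noise, Boadi, Breit and Moyo \cite{BBM} constructed dissipative measure-valued martingale solutions, proved weak--strong uniqueness, and obtained Markov selections.

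Our main result states that, for $\alpha$ small, problem \eqref{i1}--\eqref{i3} has one and only one bounded weak solution for any bounded measurable datum without vacuum, and that this solution exists for all time with probability one. Uniqueness requires no admissibility condition, so it holds in the kind of class in which it fails in \cite{BFH}. The noise is fixed in advance and may be arbitrarily weak. This distinguishes the result from those on delayed blow-up for viscous equations \cite{FGL,FL}, in which the noise is chosen according to the size of the data and the conclusion holds with high probability. To the best of our knowledge, no global well-posedness theorem for large data was previously available for the multidimensional isentropic Euler system with a prescribed, formally conservative noise.

\bigskip

The underlying mechanism is the \emph{anomalous regularization} of the Kraichnan model, whose solution theory goes back to Le Jan and Raimond \cite{LJR}. Coghi and Maurelli \cite{CM} discovered that this noise is coercive in negative Sobolev norms and deduced uniqueness for the two-dimensional vorticity equation; see \cite{BG,BGM,JL,LT} for further incompressible models. Our uniqueness proof follows their idea. Passive scalars gain almost $1-\alpha$ derivatives, as shown by Galeati, Grotto and Maurelli \cite{GGM}. Drivas, Galeati and Pappalettera \cite{DGP} related this gain to Yaglom's law and proved $L^\infty$ smoothing, and Galeati, Luongo and Pappalettera \cite{GLP} treated active scalars. Lemma \ref{Lyag} below is a nonlinear version of the computation with structure functions in \cite{DGP}.

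The principal obstacle for \eqref{i1}, \eqref{i2} is the absence of a maximum principle. The flux is Lipschitz only as long as $\vr$ and $u$ are bounded, and quadratic estimates do not prevent these bounds from blowing up. Our main tool is an \emph{effective viscosity inequality}, Proposition \ref{Peff}. For convex functions of $(\vr,\vr u)$, the noise produces the same estimates as a viscosity $\nu\Del$ acting on both equations, where $\nu\sim\ell^{2\alpha}$ and gradients are replaced by difference quotients at a scale $\ell$ of our choice. As long as the solution stays in a suitable convex set indexed by a large number $M$, the error is at most a power of $M$ times $\ell^{1/4}$. We take for $\ell$ a large negative power of $M$. If $\alpha$ is small, then $\nu^{-1}$ is only a small power of $M$, and parabolic estimates can absorb this loss.

The parabolic estimates use density-weighted moments of the velocity, in the spirit of Mellet and Vasseur \cite{MV}, and play the size of the velocity against that of $\log\vr$. Huang, Meng and Zhang \cite{HMZ} used arguments of this kind to construct large global solutions of a Navier--Stokes--Korteweg system, which is closely related to the Euler system with artificial viscosity.

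Section \ref{M} contains the definition of solutions and the main theorem. Uniqueness is proved in Section \ref{TP}. In Section \ref{TR} we introduce a truncated problem, and in Section \ref{DG} we reduce pointwise bounds for it to bounds in measure. The effective viscosity inequality is the subject of Section \ref{EV}. It is used in Section \ref{GB} to show that the truncation is unlikely ever to be active. The proof is concluded in Section \ref{GS}.

\section{Problem formulation and main results}\label{M}

We fix a stochastic basis $(\Omega,\mathfrak F,(\mathfrak F_t)_{t\ge0},\p)$ satisfying the usual conditions and carrying independent $(\mathfrak F_t)$-Wiener processes $\beta_i$. The $\sigma_i$ enumerate the smooth solenoidal fields
\[
\sqrt\lambda\,|k|^{-\frac N2-\alpha}e_{k,l}\cos(2\pi k\cdot x),\qquad \sqrt\lambda\,|k|^{-\frac N2-\alpha}e_{k,l}\sin(2\pi k\cdot x),\qquad k\in\Z^N\setminus\{0\},
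\]
where $(e_{k,l})_{l=1}^{N-1}$ is an orthonormal basis of $k^\perp$. Then \eqref{i3} holds, and the symmetries of the lattice give $\Q(0)=2\mu\I$ for some $\mu>0$. Integrals with no indication of domain or variable are taken over $x\in\TN$, and $\|\cdot\|$ is the norm of $L^2(\TN)$. We write
\[
U=(\vr,m),\qquad m=\vr u,\qquad F(U)=\Big(m,\ \frac{m\otimes m}{\vr}+\vr^\gamma\I\Big),\qquad F(0)=0.
\]
As is customary for the Kraichnan model, \eqref{i1}, \eqref{i2} is understood in its It\^o form. This is the case $\kappa=0$ of
\begin{equation}\label{M1}
\D U+\Div F(U)\dt+\sum_i(\sigma_i\cdot\Grad)U\,\D\beta_i=(\mu+\kappa)\Del U\dt,\qquad U(0)=U_0,
\end{equation}
where $\kappa\in[0,1]$ is an artificial viscosity. The data $U_0=(\vr_0,\vr_0u_0)$ are deterministic measurable functions such that, for some $D\ge1$,
\begin{equation}\label{M2}
D^{-1}\le\vr_0\le D,\qquad |u_0|\le D.
\end{equation}

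\begin{Definition}\label{D1}
Let $\tau$ be a bounded stopping time. A process $U=(\vr,m)$ is a \emph{bounded weak solution} of \eqref{M1} up to $\tau$ if
\begin{enumerate}[i)]
\item $U(\cdot\wedge\tau)$ is adapted and has weakly continuous paths in $L^2(\TN;\R^{1+N})$;
\item for a.e.\ $\omega$ there is $\Lambda(\omega)<\infty$ such that $0\le\vr\le\Lambda$ and $|m|\le\Lambda\vr$ a.e.\ in $(0,\tau)\times\TN$;
\item for all $\varphi\in C^\infty(\TN;\R^{1+N})$ and $t\ge0$ we have $\p$-a.s.
\begin{align*}
\int\big(U(t\wedge\tau)-U_0\big)\cdot\varphi&=\int_0^{t\wedge\tau}\!\!\int\big[F(U):\Grad\varphi+(\mu+\kappa)U\cdot\Del\varphi\big]\,\D t'\\
&\quad+\sum_i\int_0^{t\wedge\tau}\Big(\int U\cdot(\sigma_i\cdot\Grad)\varphi\Big)\D\beta_i .
\end{align*}
\end{enumerate}
It is \emph{global} if this holds with $\tau=T$ for every $T>0$.
\end{Definition}

\begin{Remark}
The It\^o correction $\mu\Del U$ does not make the problem parabolic. Since
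\begin{equation}\label{M3}
\sum_i\|(\sigma_i\cdot\Grad)U\|^2=2\mu\|\Grad U\|^2,
\end{equation}
its contribution to the $L^2$ balance is cancelled exactly. For constant fields $\sigma_i$, equation \eqref{M1} with $\kappa=0$ would be the deterministic Euler system in a randomly translated frame.
\end{Remark}

The energy is $\EN(U)=\frac12\vr|u|^2+\Pi(\vr)$, where $\Pi(\vr)=\vr^\gamma/(\gamma-1)$ if $\gamma>1$ and $\Pi(\vr)=\vr\log\vr+1$ if $\gamma=1$.

\begin{Theorem}\label{MT}
Let $N=2$ and $\gamma\ge1$, or $N=3$ and $1\le\gamma<3$. There is $\alpha_0=\alpha_0(N,\gamma)>0$ such that the following holds for every $\alpha\in(0,\alpha_0)$, every $\lambda>0$, and all data satisfying \eqref{M2}.
\begin{enumerate}[a)]
\item \emph{Existence.} Problem \eqref{M1} with $\kappa=0$ has a global bounded weak solution $U$. Almost surely, for all $T>0$,
\[
\vr,\ \vr^{-1},\ u\in L^\infty((0,T)\times\TN)\cap L^2(0,T;H^{7/8}(\TN)).
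\]
\item \emph{Uniqueness.} Any bounded weak solution up to a stopping time $\tau$ with the same data coincides $\p$-a.s.\ with $U$ on $[0,\tau]$.
\item \emph{Local energy inequality.} For every $\varphi\in C^\infty(\TN)$, $\varphi\ge0$, we have $\p$-a.s., for a.a.\ $t_1<t_2$ including $t_1=0$,
\[
\Big[\int\EN\varphi\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big[(\EN+\vr^\gamma)u\cdot\Grad\varphi+\mu\EN\Del\varphi\big]\dt+\sum_i\int_{t_1}^{t_2}\Big(\int\EN\sigma_i\cdot\Grad\varphi\Big)\D\beta_i .
\]
\item \emph{Stability and vanishing viscosity.} Statements a), b) hold also for $\kappa\in(0,1]$. Let $\kappa_n\in[0,1]$, $\kappa_n\to0$, and let $U_{0,n}$ satisfy \eqref{M2} with a fixed $D$ and converge to $U_0$ weakly in $L^2$. Then the corresponding solutions converge to $U$ in probability, strongly in $L^2((0,T)\times\TN)$, for every $T>0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
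The theorem includes the isothermal gas, all polytropic gases with $1<\gamma\le\frac53$, and the shallow water system. The data may be discontinuous and arbitrarily large.
\end{Remark}

\begin{Remark}
Uniqueness holds for all $\alpha<\frac12$ and $\gamma\ge1$, with vacuum allowed, see Corollary \ref{Cuni}. The number $\alpha_0$ produced by the existence proof is small, and we make no attempt to optimize it. The range of $\gamma$ has a heuristic explanation. At a length $\ell$ the noise competes with velocities and sound speeds of order $\ell^{2\alpha-1}$. A concentration of this size has energy $\ell^{N-2(1-2\alpha)\gamma/(\gamma-1)}$. For small $\alpha$, the energy bound excludes it as $\ell\to0$ precisely when $(N-2)\gamma<N$.
\end{Remark}

The proof of existence has three stages.
\begin{itemize}
\item[(i)] We cut off the flux near the boundary of a convex set of states $\{\zeta\le4\}$ depending on $M$. In the variables $(\log\vr,u)$ the truncated problem obeys Sobolev estimates that are polynomial in $M$ (Lemma \ref{Lreg}).
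\item[(ii)] If the set where $\zeta>1$ has measure less than a large negative power of $M$, then with high probability $\zeta\le2$ everywhere, so the cut-off is not active (Proposition \ref{Pdg}).
\item[(iii)] Until the cut-off becomes active, the effective viscosity inequality and the structure of the Euler system show that this measure is indeed so small (Proposition \ref{Pglob}).
\end{itemize}

\section{The two-point operator}\label{TP}

In this section $0<\alpha<\frac12$, and constants depend only on $N,\alpha,\lambda$. Put
\[
\DD(y)=\Q(0)-\Q(y).
\]
This matrix field is symmetric, even and divergence free. Fix a radial $\phi\in C_c^\infty(\{\frac12<|y|<1\})$ with $\phi\ge0$ and unit integral, and write $\phi_\ell(y)=\ell^{-N}\phi(y/\ell)$.

\subsection{A fundamental solution}

\begin{Lemma}\label{Lker}
For $0<\ell\le\frac14$ there are even functions $G_\ell\ge0$ and $J_\ell$, supported in $\{|y|\le\ell\}$, such that $\|G_\ell\|_{L^1}+\|J_\ell\|_{L^1}\le C\ell^{2-2\alpha}$ and
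\begin{equation}\label{T1}
\int_{\TN}G_\ell\,\DD:\nabla^2S\dy=\int_{\TN}(\phi_\ell+J_\ell)S\dy-S(0)\qquad\mbox{for all }S\in C^2(\TN).
\end{equation}
The function $G_\ell$ is smooth off the origin. Near the origin it differs by a constant from a positive multiple of $|y|^{2-2\alpha-N}$.
\end{Lemma}

\begin{proof}
Let $a(\xi)=\lambda|\xi|^{-N-2\alpha}(\I-\xi\otimes\xi/|\xi|^2)$ and
\[
\DD_0(y)=\int_{\R^N}(1-\cos2\pi\xi\cdot y)\,a(\xi)\,\D\xi .
\]
This field is divergence free, homogeneous of degree $2\alpha$, and covariant under orthogonal maps. Hence $\DD_0(y)y=c_0|y|^{2\alpha}y$ with $c_0>0$.

Multiply $a$ by a smooth radial function that vanishes near $0$ and equals $1$ for $|\xi|\ge1$, and let $\widetilde\Q$ be the inverse Fourier transform of the product. It is continuous, smooth off the origin, and rapidly decreasing at infinity with all derivatives. Poisson's formula gives $\Q=\sum_{k\in\Z^N}\widetilde\Q(\cdot+k)$. Moreover $\widetilde\Q(0)-\widetilde\Q-\DD_0$ is smooth, being an integral over $|\xi|\le1$. Thus $\DD_1=\DD-\DD_0$ is smooth for $|y|<\frac12$. It is also even, divergence free and zero at the origin, so $\DD_1=O(|y|^2)$.

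Let $G_\ell$ be the radial function that vanishes for $|y|\ge\ell$ and has radial derivative
\[
G_\ell'(R)=-\frac{1}{c_0|S^{N-1}|R^{N-1+2\alpha}}\int_{|y|>R}\phi_\ell\dy .
\]
Then $|\nabla^jG_\ell|\le C|y|^{2-2\alpha-N-j}$ for $j\le3$, uniformly in $\ell$. If $\overline S(R)$ denotes the spherical mean of $S$, then
\[
\int_{\TN} G_\ell\,\DD_0:\nabla^2S\dy=-\int_{\TN}\DD_0\nabla G_\ell\cdot\nabla S\dy=\int_0^\ell\overline S'(R)\int_{|y|>R}\phi_\ell\dy\,\D R=\int_{\TN}\phi_\ell S\dy-S(0).
\]
In the term containing $\DD_1$ we integrate by parts twice, which gives \eqref{T1} with $J_\ell=\DD_1:\nabla^2G_\ell$. The pointwise bounds show that no boundary terms arise at the origin, and they give the $L^1$ estimates.
\end{proof}

\subsection{Stability and uniqueness}

\begin{Lemma}\label{Lstab}
Let $\kappa\ge0$ and let $\tau$ be a bounded stopping time. Let $\theta$ be an adapted, weakly continuous $L^2$-valued process, with deterministic $\theta(0)$, which solves
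\[
\D\theta+\Div f\dt+\sum_i(\sigma_i\cdot\Grad)\theta\,\D\beta_i=(\mu+\kappa)\Del\theta\dt
\]
weakly on $[0,\tau]$. Suppose that $\|f\|\le\Lambda\|\theta\|+g$, where $f,\Lambda,g$ are progressively measurable, $\Lambda\ge1$, and $\Lambda\in L^\infty(0,\tau)$, $g\in L^2(0,\tau)$ $\p$-a.s. Then, with $b=\frac{2-2\alpha}{1-2\alpha}$,
\[
\E\int_0^\tau\exp\Big(-C\int_0^t\Lambda^b\,\D t'\Big)\|\theta\|^2\dt\le C\|\theta(0)\|^2_{H^{\alpha-1}}+C\,\E\int_0^\tau g^2\dt .
\]
\end{Lemma}

\begin{proof}
{\bf Step 1:} Since $0<2-2\alpha<N$, the Fourier coefficients of $G_{1/4}$ are asymptotic to a positive multiple of $|k|^{2\alpha-2}$. Adding an even trigonometric polynomial, we obtain a kernel $P$ with $\widehat P(k)$ comparable to $(1+|k|)^{2\alpha-2}$ for all $k$. By \eqref{T1} there is $h\in L^1(\TN)$ such that
\[
\int_{\TN} P\,\DD:\nabla^2S\dy=\int_{\TN} hS\dy-S(0).
\]
In particular $\DD:\nabla^2P=h$ off the origin.

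Let $P_\ep=P*\phi_\ep*\phi_\ep$, so that $0\le\widehat P_\ep\le\widehat P$. We have $|\nabla^2P_\ep|\le C\ep^{-N-2\alpha}$ for $|y|\le4\ep$, and $|\nabla^2P_\ep-\nabla^2P|\le C\ep|y|^{-N-2\alpha-1}$ for $|y|>4\ep$. As $|\DD|\le C|y|^{2\alpha}$, the functions $\DD:\nabla^2P_\ep$ are bounded in $L^1$. Their Fourier coefficients are therefore uniformly bounded, and they converge to $\widehat h(k)-1$.

\medskip
{\bf Step 2:} Apply It\^o's formula to $\la\theta,P_\ep*\theta\ra$, where the bracket is the scalar product of $L^2$. The quadratic variation contributes $-\la\theta,(\Q:\nabla^2P_\ep)*\theta\ra$. The drift is thus
\[
\la\theta,(\DD:\nabla^2P_\ep)*\theta\ra+2\kappa\la\theta,\Delta P_\ep*\theta\ra+2\la f,\nabla P_\ep*\theta\ra,
\]
and its second term is non-positive. Let $w(t)=\exp(-C_0\int_0^t\Lambda^b\,\D t')$. Let $\tau_n$ be the minimum of $\tau$ and the first time at which the time integral of $\|\theta\|^4+\|f\|^2+\Lambda^{2b}$ reaches $n$. We take the expectation of $w\la\theta,P_\ep*\theta\ra\ge0$ at time $\tau_n$ and let $\ep\to0$ by dominated convergence. This gives
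\[
0\le C\|\theta(0)\|_{H^{\alpha-1}}^2+\E\int_0^{\tau_n}w\Big[-\|\theta\|^2+\la\theta,h*\theta\ra+2\la f,\nabla P*\theta\ra-C_0\Lambda^b\la\theta,P*\theta\ra\Big]\dt .
\]
By the Riemann--Lebesgue lemma, $\la\theta,h*\theta\ra\le\frac14\|\theta\|^2+C\|\theta\|^2_{H^{\alpha-1}}$. Furthermore
\[
\|\nabla P*\theta\|\le C\|\theta\|_{H^{2\alpha-1}}\le C\|\theta\|^{1-2/b}\|\theta\|_{H^{\alpha-1}}^{2/b},
\]
whence $2\la f,\nabla P*\theta\ra\le\frac14\|\theta\|^2+C\Lambda^b\|\theta\|_{H^{\alpha-1}}^2+Cg^2$. It remains to take $C_0$ large and let $n\to\infty$.
\end{proof}

\begin{Corollary}\label{Cuni}
Let $0<\alpha<\frac12$, $\gamma\ge1$ and $\kappa\in[0,1]$. Two bounded weak solutions $U$, $U'$ of \eqref{M1} up to $\tau$, $\tau'$, with the same data, coincide $\p$-a.s.\ on $[0,\tau\wedge\tau']$.
\end{Corollary}

\begin{proof}
The entries of $\nabla_UF$ are polynomials in $u$ and $\vr^{\gamma-1}$. Hence $F$ is Lipschitz on each of the convex sets $\{0\le\vr\le R,\ |m|\le R\vr\}$. Apply Lemma \ref{Lstab} with $\theta=U-U'$, $f=F(U)-F(U')$, $g=0$ and $\Lambda=1+\|f\|/\|\theta\|$, where $0/0=0$.
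\end{proof}

\section{Truncated problem}\label{TR}

From now on
\[
0<\alpha<\tfrac18,\qquad r=\tfrac78,
\]
and $T$, $D$ are fixed. The parameter $M$ is always assumed sufficiently large. The following convention is essential. \emph{Constants $C$ may depend on $N,\gamma,\alpha,\lambda,T,D$. Exponents $c$ do not depend on $\alpha,\lambda,T,D$. Neither depends on $M$, $\kappa$, $\ell$, the index $k$ of Section \ref{DG}, or any stopping time.}

\subsection{The state space}

Along with $U$ we use the coordinates
\[
V=(v,u),\qquad v=\log\vr,
\]
and we regard a function of the state as a function of either $U$ or $V$. For $\xi=(\xi^v,\xi^u)\in\R\times\R^N$, let $\HH_a[\xi]$ be the Hessian of $a$ \emph{with respect to $U$}, evaluated on the tangent vector whose $V$-coordinates are $\xi$. Along a straight line in the $U$-space we have $v''=-(v')^2$ and $u''=-2v'u'$. Therefore
\begin{equation}\label{R1}
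\HH_a[\xi]=\nabla_V^2a[\xi,\xi]-\partial_va\,(\xi^v)^2-2\xi^v\,\xi^u\cdot\nabla_ua .
\end{equation}
In particular
\begin{equation}\label{R2}
\HH_{\vr\Phi(u)}[\xi]=\vr\nabla_u^2\Phi[\xi^u,\xi^u],\qquad \HH_{\eta(\vr)}[\xi]=\vr^2\eta''(\vr)(\xi^v)^2 .
\end{equation}
For a matrix $\Xi$ with columns $\Xi_1,\dots,\Xi_N\in\R^{1+N}$ we put $\HH_a[\Xi]=\sum_j\HH_a[\Xi_j]$.

Write $\la u\ra=(1+|u|^2)^{1/2}$, and set
\[
L=M^{2\gamma+6},\qquad \Phi_M(t,u)=\exp\big(M^3\la u\ra-L(1+t)\big).
\]
On the convex cone $\mathcal O=\{\vr>0,\ |u|<L\}$ we define
\begin{equation}\label{R3}
\zeta(t,U)=\frac\vr M+\frac1L\log\frac M\vr+\vr\,\Phi_M(t,u)+\frac{|u|^2}{L^4},\qquad K_t=\{U\in\mathcal O\ |\ \zeta(t,U)\le4\}.
\end{equation}
The sum of the first two terms of $\zeta$ is non-negative. Hence, for $0\le t\le T$,
\begin{equation}\label{R4}
Me^{-4L}\le\vr\le5M,\qquad \vr\,\Phi_M\le4,\qquad |u|\le(5+T)LM^{-3}\qquad\mbox{on }K_t .
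\end{equation}
So $K_t$ is a compact subset of $\mathcal O$. It increases with $t$, because $\partial_t\zeta\le0$. By \eqref{R1}, $\HH_{|u|^2}[\xi]\ge|\xi^u|^2-4|u|^2(\xi^v)^2$. Together with \eqref{R2} this gives
\begin{equation}\label{R5}
\HH_\zeta[\xi]\ge(L^{-1}-4L^{-2})(\xi^v)^2+L^{-4}|\xi^u|^2\ge L^{-4}|\xi|^2\qquad\mbox{on }\mathcal O.
\end{equation}
Each term in \eqref{R3} is also convex in $V$. Thus $K_t$ \emph{is convex in both systems of coordinates}. Finally, \eqref{M2} implies $\zeta(0,U_0)\le1$.

\begin{Definition}
A smooth function $a(t,V)$, possibly depending on $M$, is \emph{tame} if it and each of its derivatives with respect to $(t,V)$ admit a bound $CM^c$ for $0\le t\le T$, $U\in K_t$. Tame functions of $(t,V,V')$ are defined in the same way, with $U,U'\in K_t$.
\end{Definition}

In estimates involving a tame function, $C$ and $c$ may depend on the bounds of finitely many of its derivatives. By \eqref{R4}, the functions $V$, $\zeta$, $\vr\Phi_M$ and all positive powers of $\vr$ are tame. The function $1/\vr$ is not, which is the reason for using the coordinates $V$.

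\subsection{Viscous approximation}

Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
\[
F_M(t,U)=\big(1-\chi(2\zeta-6)\big)F(U)\quad\mbox{for }U\in K_t,\qquad F_M(t,U)=0\quad\mbox{otherwise}.
\]
This flux is smooth and compactly supported, and it equals $F$ where $\zeta\le3$. On $K_t$ it is $\vr$ times a tame function, while $\nabla_UV$ is $\vr^{-1}$ times a polynomial in $u$. Consequently, for any function $a$ of the state and any $K_t$-valued $U\in H^1$,
\begin{equation}\label{R6}
\nabla_Ua\cdot\Div F_M(t,U)=\sum_j\nabla_Va\cdot\A_j(t,V)\partial_jV,\qquad\mbox{with tame matrices }\A_j .
\end{equation}

For $0<\kappa\le1$ consider
\begin{equation}\label{R7}
\D U+\Div F_M(t,U)\dt+\sum_i(\sigma_i\cdot\Grad)U\,\D\beta_i=(\mu+\kappa)\Del U\dt,\qquad U(0)=U_0 .
\end{equation}
By \eqref{M3} and the Lipschitz continuity of $F_M$, the coefficients are hemicontinuous, weakly monotone, coercive and of linear growth in the triple $H^1\subset L^2\subset H^{-1}$. Under these conditions the theorem of Krylov and Rozovskii (see \cite[Theorem 4.2.4]{LR}) provides a unique adapted solution
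\[
U\in L^2\big(\Omega;C([0,T];L^2)\cap L^2(0,T;H^1)\big).
\]
\emph{Until the end of Section \ref{GB}, $U$ denotes this solution, and all stopping times are bounded by $T$.} The mass $\int\vr$ is constant in time.

Let $\eta(t,U)$ be smooth with bounded second derivatives. We mollify \eqref{R7} in $x$, apply It\^o's formula, integrate over $\TN$, and remove the mollification using $U\in L^2(0,T;H^1)$ and \eqref{M3}. The stochastic integrals vanish since $\Div\sigma_i=0$, and the terms containing $\mu$ cancel. Thus, $\p$-a.s.\ for all $t$,
\begin{equation}\label{R8}
\Big[\int\eta\Big]_0^t+\kappa\int_0^t\!\!\int\sum_j\nabla_U^2\eta[\partial_jU,\partial_jU]\,\D t'=\int_0^t\!\!\int\big(\partial_t\eta-\nabla_U\eta\cdot\Div F_M\big)\,\D t' .
\end{equation}
Fix $t_1\le T$ and an affine function $l$ with $l\le0$ on $K_{t_1}$. Take $\eta=f(l(U))$, where $f$ is convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $t\le t_1$ the right-hand side of \eqref{R8} vanishes, so $l(U)\le0$. Using countably many $t_1$ and $l$ we conclude that, $\p$-a.s.,
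\[
U(t,x)\in K_t\qquad\mbox{for all }t\in[0,T]\mbox{ and a.a.\ }x .
\]
In particular $V\in L^2(\Omega\times(0,T);H^1)$. Also, \eqref{R8} holds for any $\eta$ that is smooth near the range of $(t,U)$, and its second integrand equals $\HH_\eta[\Grad V]$.

\subsection{A two-point inequality}

For $y\in\TN$, a prime will denote evaluation at $x+y$. Let $\Gamma(t,U,U')$ be smooth near $\{0\le t\le T,\ U,U'\in K_t\}$, non-negative on this set, and zero for $U=U'$. Define
\begin{align*}
S(t,y)&=\int\Gamma(t,U,U'),\\
\mathcal V(t,y)&=\kappa\sum_j\int\nabla^2_{(U,U')}\Gamma\big[(\partial_jU,\partial_jU'),(\partial_jU,\partial_jU')\big],\\
\mathcal N(t,y)&=\int\Big(\partial_t\Gamma-\sum_j\nabla_V\Gamma\cdot\A_j(t,V)\partial_jV-\sum_j\nabla_{V'}\Gamma\cdot\A_j(t,V')\partial_jV'\Big).
\end{align*}

\begin{Lemma}\label{Lyag}
There is $C$, depending only on $N,\alpha,\lambda$, such that for all such $\Gamma$, all $\ell\le\frac14$ and all stopping times $\tau$,
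\[
\ell^{2\alpha-2}\,\E\int_0^\tau\!\!\int_{\TN}\phi_\ell(y)S(t,y)\dy\dt\le C\sup_{|y|\le\ell}\E\Big[S(\tau,y)+\int_0^\tau\big(\mathcal V^++|\mathcal N|+S\big)(t,y)\dt\Big].
\]
\end{Lemma}

\begin{proof}
If $U(t)\in H^1$, then $S(t,\cdot)\in C^2(\TN)$ and
\[
\partial_{y_j}\partial_{y_l}S=-\int\nabla_U\nabla_{U'}\Gamma[\partial_jU,\partial_lU'].
\]
This follows by differentiating once, replacing $x$ by $x-y$, and differentiating again.

The process $U'$ solves \eqref{R7} with the fields $\sigma_i(\cdot+y)$. We apply It\^o's formula to $S(t,y)$ for fixed $y$, justified as for \eqref{R8}. The unmixed second derivatives of $\Gamma$ produced by $\mu\Del$ cancel those produced by the quadratic variation. The mixed ones add up to
\[
\sum_{j,l}\big(\Q_{jl}(y)-2\mu\delta_{jl}\big)\int\nabla_U\nabla_{U'}\Gamma[\partial_jU,\partial_lU']=\DD(y):\nabla_y^2S .
\]
The stochastic integral is a square integrable martingale by \eqref{M3}. Hence
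\[
\E\int_0^\tau\DD:\nabla_y^2S\dt=\E\Big[S(\tau,y)-S(0,y)+\int_0^\tau(\mathcal V-\mathcal N)\dt\Big].
\]
Now integrate against $G_\ell\ge0$, and use Lemma \ref{Lker} together with $S(t,0)=0$ and $S(0,y)\ge0$.
\end{proof}

\section{De Giorgi iteration}\label{DG}

\subsection{Regularity on level sets}

For $k\ge1$ let $z_k=2-2^{1-k}$ and $\chi_k(z)=\chi(2^k(z-z_k))$. Thus $\chi_k=0$ for $z\le z_k$ and $\chi_k=1$ for $z\ge z_{k+1}$. For $k\le0$ let $\chi_k\equiv1$. Put
\[
h_k=\chi_k(\zeta)\,(1,V)\in\R^{2+N}
\]
and, evaluating along the solution,
\[
X_k(t)=\sup_{[0,t]}\|h_k\|^2+\int_0^t\|h_k\|_{H^r}^2\,\D t',\qquad Y_k(t)=\int_0^t\|h_k\|^2_{H^{1/2}}\,\D t' .
\]
The symbol $B_k$ stands for any quantity of the form $C^{k+1}M^c$.

Suppose that $a(t,V)$ vanishes wherever $\chi_k(\zeta)\ne1$, and let $\|a\|_{C^1}$ be its $C^1$ norm in $V$ over $K_t$. If $\chi_k(\zeta)=1$ at one of two states $V,V'$, then $|V-V'|\le CM^c|h_k(V)-h_k(V')|$. Otherwise $a$ vanishes at both. In either case
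\[
|a(V)-a(V')|\le CM^c\|a\|_{C^1}|h_k(V)-h_k(V')|,\qquad |a(V)|\le\|a\|_{C^1}|h_k(V)| .
\]
The characterization of fractional Sobolev norms by differences yields
\begin{equation}\label{G1}
\|a(t,V)\|_{H^s}\le CM^c\|a\|_{C^1}\|h_k\|_{H^s},\qquad s\in\{0,\tfrac12,r\}.
\end{equation}
Since $\chi_k'=0$ wherever $\chi_k=1$, we also have
\begin{equation}\label{G2}
a\,\partial_jV=a\,\partial_j(\chi_k(\zeta)V)\qquad\mbox{a.e.}
\end{equation}

\begin{Lemma}\label{Lreg}
We have
\begin{equation}\label{G3}
\E\int_0^T\big(\|V\|_{H^r}^2+\kappa\|\Grad V\|^2\big)\dt\le CM^c,
\end{equation}
and, for every $k\ge3$ and every stopping time $\tau$,
\begin{equation}\label{G4}
\E X_k(\tau)\le B_k\,\E Y_{k-2}(\tau).
\end{equation}
\end{Lemma}

\begin{proof}
Let $k=0$ or $k\ge3$. We shall use the inequality $|\int f\partial_jg|\le C\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}$, together with \eqref{G1}, \eqref{G2} for the index $k-2$.

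\medskip
{\bf Step 1:} Let $\eta=\int_0^\zeta\chi_{k-1}(z)\,\D z$. Then $\eta\ge0$, $\partial_t\eta\le0$, and $\HH_\eta[\xi]\ge L^{-4}\chi_{k-1}(\zeta)|\xi|^2$ by \eqref{R5}. The gradient of $\eta$ vanishes wherever $\chi_{k-2}(\zeta)\ne1$. Hence \eqref{R6} and \eqref{R8} give
\begin{equation}\label{G5}
\sup_{[0,\tau]}\int\eta+\kappa L^{-4}\int_0^\tau\!\!\int\chi_{k-1}(\zeta)|\Grad V|^2\dt\le2\int\eta(0,U_0)+B_kY_{k-2}(\tau).
\end{equation}
If $k\ge3$, then $\eta(0,U_0)=0$. Also $|h_k|^2\le B_k\eta$, because $\eta\ge C^{-1}2^{-k}$ for $\zeta\ge z_k$. If $k=0$, then $\eta(0,U_0)\le1$ and $|h_0|^2\le B_0$.

\medskip
{\bf Step 2:} We apply Lemma \ref{Lyag} to $\Gamma=|h_k-h_k'|^2$. The function $h_k$ and its first and second derivatives in $(t,V)$ are bounded by $B_k\chi_{k-1}(\zeta)$. Using \eqref{R1} we get
\[
S\le4\|h_k\|^2,\qquad \mathcal V^+\le B_k\,\kappa\int\chi_{k-1}(\zeta)|\Grad V|^2,\qquad \int|\partial_t\Gamma|\le B_k\|h_{k-2}\|^2 .
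\]
The coefficient of $\partial_jV$ in $\mathcal N$ is the product of $-2(h_k-h_k')$ and $\nabla_Vh_k\,\A_j$. Both factors are bounded by $B_k$ in $L^\infty$ and, by \eqref{G1}, by $B_k\|h_{k-2}\|_{H^{1/2}}$ in $H^{1/2}$. The same is therefore true of their product. By \eqref{G2} we may replace $\partial_jV$ by $\partial_j(\chi_{k-2}(\zeta)V)$. The term containing $\partial_jV'$ is symmetric. Thus $|\mathcal N|\le B_k\|h_{k-2}\|_{H^{1/2}}^2$, and Step 1 gives
\[
\E\int_0^\tau\!\!\int_{\TN}\phi_\ell(y)\|h_k'-h_k\|^2\dy\dt\le\ell^{2-2\alpha}B_k\big(1_{k=0}+\E Y_{k-2}(\tau)\big).
\]

\medskip
{\bf Step 3:} Multiply by $\ell^{-1-2r}$ and integrate over $0<\ell<\frac14$. The right-hand side is integrable because $r<1-\alpha$. For $|y|\le\frac18$, the integral $\int_0^{1/4}\phi_\ell(y)\ell^{-1-2r}\D\ell$ is a positive multiple of $|y|^{-N-2r}$. Together with Step 1 we obtain
\[
\E X_k(\tau)\le B_k\big(1_{k=0}+\E Y_{k-2}(\tau)\big),
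\]
which contains \eqref{G4}. For $k=0$ we have $Y_{-2}=Y_0$, and $\E X_0(T)$ is finite since $\kappa>0$. The interpolation inequality
\begin{equation}\label{G6}
\|h\|_{H^{1/2}}^2\le\big(\|h\|^2\big)^{3/7}\big(\|h\|_{H^r}^2\big)^{4/7}
\end{equation}
and Young's inequality give $\E X_0(T)\le CM^c$. In view of \eqref{G5}, this proves \eqref{G3}.
\end{proof}

\subsection{From bounds in measure to pointwise bounds}

Let $|\{\zeta>z\}|$ denote the Lebesgue measure of $\{x\ |\ \zeta(t,U(t,x))>z\}$. We introduce the stopping time
\begin{equation}\label{G7}
\tau_*=\inf\Big\{t\in[0,T]\ \Big|\ \int_0^t|\{\zeta>2\}|\,\D t'>0\Big\}\wedge T .
\end{equation}
Up to $\tau_*$, the flux $F_M$ agrees with $F$ in a neighbourhood of the values of $U$.

\begin{Proposition}\label{Pdg}
There are $c_*,b_*>0$, depending only on $N$ and $\gamma$, such that for every stopping time $\tau$,
\[
\p\big(\tau_*\le\tau,\ \tau_*<T\big)\le CM^{c_*}\Big(\E\int_0^\tau|\{\zeta>1\}|\dt\Big)^{b_*}.
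\]
\end{Proposition}

\begin{proof}
{\bf Step 1:} We have $|h_{k+1}|^2\le CM^c|h_k|^{2+4r/N}$, since $|h_k|\ge1$ wherever $h_{k+1}\ne0$. The Gagliardo--Nirenberg inequality $\int|h|^{2+4r/N}\le C\|h\|^{4r/N}\|h\|_{H^r}^2$ then gives
\[
\int_0^\tau\|h_{k+1}\|^2\dt\le CM^cX_k(\tau)^{1+2r/N}.
\]
Also $\|h_{k+1}\|_{H^r}\le B_k\|h_k\|_{H^r}$ by \eqref{G1}. So \eqref{G6} implies, pathwise,
\begin{equation}\label{G8}
Y_{k+1}(\tau)\le B_kX_k(\tau)^{1/\vartheta},\qquad \frac1\vartheta=1+\frac3{4N}.
\end{equation}

\medskip
{\bf Step 2:} Let $k=1+3j$, $j\ge0$. Choose $B=CM^c\ge1$ and $C_0\ge1$ so that $BC_0^j$ dominates the constants in \eqref{G4} and \eqref{G8} for the index $k+2$. Define $R>1$ by $R^{1-\vartheta}=2C_0^2$, and put $y_j=y_0R^{-j}$, where $y_0>0$. We apply \eqref{G4} at the minimum of $\tau$ and the first time at which $Y_k$ reaches $y_j$. By \eqref{G8} and Chebyshev's inequality,
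\begin{align*}
\p\big(Y_k(\tau)<y_j,\ Y_{k+3}(\tau)\ge y_{j+1}\big)&\le\p\Big(Y_k(\tau)<y_j,\ X_{k+2}(\tau)\ge\big(y_{j+1}/(BC_0^j)\big)^\vartheta\Big)\\
&\le(BC_0^j)^2\,y_j\,y_{j+1}^{-\vartheta}=B^2R^\vartheta y_0^{1-\vartheta}2^{-j}.
\end{align*}
For every $k$ we have $Y_k(\tau)\ge\int_0^\tau|\{\zeta>2\}|\dt$, and $y_j\to0$. Summing over $j$ we get
\[
\p\Big(\int_0^\tau|\{\zeta>2\}|\dt>0\Big)\le y_0^{-1}\E Y_1(\tau)+CM^cy_0^{1-\vartheta}.
\]
Let $\mathfrak m=\E\int_0^\tau|\{\zeta>1\}|\dt\le T$. By \eqref{G6}, \eqref{G1}, \eqref{G3} and H\"older's inequality, $\E Y_1(\tau)\le CM^c\mathfrak m^{3/7}$. The choice $y_0=\mathfrak m^{3/14}$ gives
\begin{equation}\label{G9}
\p\Big(\int_0^\tau|\{\zeta>2\}|\dt>0\Big)\le CM^{c_*}\mathfrak m^{b_*},\qquad b_*=\tfrac3{14}(1-\vartheta).
\end{equation}
This is trivially true also when $\mathfrak m=0$.

\medskip
{\bf Step 3:} Apply \eqref{G9} to $(\tau+\ep)\wedge T$. This time is strictly larger than $\tau_*$ on the event $\{\tau_*\le\tau,\ \tau_*<T\}$, and $\mathfrak m$ increases by at most $\ep$. Let $\ep\to0$.
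\end{proof}

\section{Effective viscosity}\label{EV}

Fix $0<\ell\le\frac14$. The symbol $\RR$ stands for any process of the form $CM^c\ell^{1/4}(1+\|V\|_{H^r}^2)$. By \eqref{G3},
\begin{equation}\label{E0}
\E\int_0^T\RR\dt\le CM^c\ell^{1/4}.
\end{equation}
We write $\delta_yV=V'-V$ and recall that
\begin{equation}\label{E1}
\|\delta_yV\|\le C\ell^{7/8}\|V\|_{H^r}\qquad\mbox{for }|y|\le\ell .
\end{equation}

\subsection{A coarse gradient}

Let $c_\phi=N/\int_{\R^N}|y|^2\phi\dy$. The role of $\Grad V$ will be played by the matrix $\Xi$ with columns
\[
\Xi_j(t,x)=\frac{c_\phi}{\ell^2}\int_{\R^N}\phi_\ell(y)\,y_j\,\delta_yV(t,x)\,1_{\{|\delta_yV(t,x)|\le\sqrt\ell\}}\dy .
\]
Its first row, which corresponds to $\Grad\log\vr$, is denoted by $\Xi^v$.

\begin{Lemma}\label{Lchain}
Let $a$ be tame and $N'=N/(N-1)$. Then
\begin{align}
\Big|\int a\,(\partial_jV-\Xi_j)\Big|&\le\RR,\label{E2}\\
\Big\|a-\int a\Big\|_{L^{N'}}&\le C\sum_j\int|\nabla_Va\cdot\Xi_j|+\RR .\label{E3}
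\end{align}
\end{Lemma}

\begin{proof}
Let $\psi$ be the smooth, compactly supported radial function with $\nabla\psi=-c_\phi y\phi$. Its integral is $1$. With $\psi_\ell=\ell^{-N}\psi(\cdot/\ell)$ we have
\[
\partial_j(\psi_\ell*a)=\frac{c_\phi}{\ell^2}\int_{\R^N}\phi_\ell(y)\,y_j\,\delta_ya\dy .
\]
Considering separately the cases $|\delta_yV|\le\sqrt\ell$ and $|\delta_yV|>\sqrt\ell$, we find
\[
\big|\delta_ya-\nabla_Va\cdot\delta_yV\,1_{\{|\delta_yV|\le\sqrt\ell\}}\big|\le CM^c\ell^{-1/2}|\delta_yV|^2 .
\]
Hence, by \eqref{E1},
\begin{equation}\label{E4}
\|\partial_j(\psi_\ell*a)-\nabla_Va\cdot\Xi_j\|_{L^1}\le CM^c\ell^{-3/2}\ell^{7/4}\|V\|_{H^r}^2\le\RR .
\end{equation}
Next, $\|a\|_{H^r}\le CM^c(1+\|V\|_{H^r})$ and $|1-\widehat\psi(\ell k)|\le C(\ell|k|)^{3/4}$. By Plancherel's identity,
\[
\Big|\int a\,\partial_j(V-\psi_\ell*V)\Big|\le C\ell^{3/4}\|a\|_{H^r}\|V\|_{H^r}\le\RR,\qquad \|a-\psi_\ell*a\|\le\RR .
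\]
The first bound and \eqref{E4}, applied to the components of $V$, give \eqref{E2}. Since $N'\le2$, the second bound, \eqref{E4} and the Sobolev--Poincar\'e inequality in $W^{1,1}$ for $\psi_\ell*a$ give \eqref{E3}.
\end{proof}

\subsection{The main inequality}

\begin{Proposition}\label{Peff}
There is $\nu_0=\nu_0(N,\alpha,\lambda)\in(0,1]$ with the following property. Let
\[
\nu=\nu_0\,\ell^{2\alpha}.
\]
If $\eta$ is tame, and $\eta\ge0$, $\HH_\eta\ge0$ on each $K_t$, then for every stopping time $\tau$,
\begin{equation}\label{E5}
\begin{split}
&\E\int\eta(\tau,U(\tau))+\nu\,\E\int_0^\tau\!\!\int\HH_\eta[\Xi]\dt\\
&\qquad\le2\int\eta(0,U_0)+2\,\E\int_0^\tau\!\!\int\big(\partial_t\eta-\nabla_U\eta\cdot\Div F_M\big)\dt+CM^c\ell^{1/4}.
\end{split}
\end{equation}
\end{Proposition}

\begin{proof}
We apply Lemma \ref{Lyag} to the defect in Jensen's inequality,
\[
\Gamma(t,U,U')=\eta(t,U)+\eta(t,U')-2\eta\Big(t,\frac{U+U'}2\Big)\ge0 .
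\]

{\bf Step 1:} The midpoint $(U+U')/2$ belongs to $K_t$, and its $V$-coordinates are
\[
\log\frac{e^v+e^{v'}}2,\qquad u+\frac{u'-u}{1+e^{v-v'}} .
\]
These are tame functions of $(V,V')$, so $\Gamma$ is tame. Both $\Gamma$ and $\partial_t\Gamma$ vanish on the diagonal, together with their first derivatives in $(V,V')$. On the diagonal $\nabla_{U'}^2\Gamma=\frac12\nabla_U^2\eta$. As $K_t$ is convex in the coordinates $V$, Taylor's formula gives
\begin{gather}
\big|\Gamma-\tfrac14\HH_\eta[\delta_yV]\big|\le CM^c|\delta_yV|^3,\label{E6}\\
\Gamma+|\partial_t\Gamma|\le CM^c|\delta_yV|^2,\qquad|\nabla_V\Gamma|+|\nabla_{V'}\Gamma|\le CM^c|\delta_yV|,\label{E7}
\end{gather}
where $\HH_\eta$ is evaluated at the state $V$.

\medskip
{\bf Step 2:} Let $|y|\le\ell$. By \eqref{E7} and \eqref{E1}, $S+\int|\partial_t\Gamma|\le\RR$. The coefficient $a$ of $\partial_jV$ in $\mathcal N$ satisfies
\[
\|a\|\le CM^c\ell^{7/8}\|V\|_{H^r},\qquad \|a\|_{H^r}\le CM^c\|V\|_{H^r}.
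\]
Therefore
\[
\Big|\int a\cdot\partial_jV\Big|\le C\|a\|_{H^{1/8}}\|V\|_{H^r}\le C\|a\|^{6/7}\|a\|_{H^r}^{1/7}\|V\|_{H^r}\le CM^c\ell^{3/4}\|V\|_{H^r}^2 .
\]
The term containing $\partial_jV'$ is symmetric, so $|\mathcal N|\le\RR$. Since $\eta$ is non-negative and convex, the midpoint contributes with a negative sign both to $S$ and to $\mathcal V$. Thus
\[
S(\tau,y)\le2\int\eta(\tau,U(\tau)),\qquad\mathcal V^+\le2\kappa\int\HH_\eta[\Grad V].
\]

\medskip
{\bf Step 3:} Apply Jensen's inequality to the non-negative quadratic form $\HH_\eta$, and then use \eqref{E6}. With $C_N$ depending only on $N$ and $\phi$, we get
\begin{align*}
\HH_\eta[\Xi]&\le C_N\ell^{-2}\int_{\R^N}\phi_\ell\,\HH_\eta[\delta_yV]\,1_{\{|\delta_yV|\le\sqrt\ell\}}\dy\\
&\le4C_N\ell^{-2}\int_{\R^N}\phi_\ell\,\Gamma\dy+CM^c\ell^{-3/2}\int_{\R^N}\phi_\ell|\delta_yV|^2\dy .
\end{align*}
The integral of the last term over $\TN$ is at most $\RR$. Lemma \ref{Lyag}, Step 2 and \eqref{E0} now give
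\[
\ell^{2\alpha}\,\E\int_0^\tau\!\!\int\HH_\eta[\Xi]\dt\le C_1\,\E\Big[\int\eta(\tau,U(\tau))+\kappa\int_0^\tau\!\!\int\HH_\eta[\Grad V]\dt\Big]+CM^c\ell^{1/4},
\]
where $C_1\ge1$ depends only on $N,\alpha,\lambda$. Set $\nu_0=1/C_1$ and use \eqref{R8}.
\end{proof}

\subsection{Consequences for the Euler system}

\begin{Corollary}\label{Ceul}
Let $\tau\le\tau_*$ be a stopping time.
\begin{enumerate}[i)]
\item We have $\int\vr^\gamma\le C$ on $[0,\tau]$ $\p$-a.s., and
\begin{equation}\label{E8}
\nu\,\E\int_0^\tau\!\!\int\vr^\gamma|\Xi^v|^2\dt\le C+CM^c\ell^{1/4}.
\end{equation}
\item If $\Phi(t,u)\ge0$ is convex in $u$ and $\vr\Phi$ is tame, then
\begin{equation}\label{E9}
\E\int(\vr\Phi)(\tau)\le2\int\vr_0\Phi(0,u_0)+\E\int_0^\tau\!\!\int\Big(2\vr\,\partial_t\Phi+\frac1\nu\vr^{2\gamma-1}\Delta_u\Phi\Big)\dt+CM^c\ell^{1/4}.
\end{equation}
\item If $\eta(\vr)$ is tame, and non-negative and convex on $(0,5M]$, then
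\begin{equation}\label{E10}
\nu\,\E\int_0^\tau\!\!\int\vr^2\eta''(\vr)|\Xi^v|^2\dt\le4\int\eta(\vr_0)+\frac4\nu\,\E\int_0^\tau\!\!\int\vr^2\eta''(\vr)|u|^2\dt+CM^c\ell^{1/4}.
\end{equation}
\end{enumerate}
\end{Corollary}

\begin{proof}
On $[0,\tau]$ we may replace $F_M$ by $F$. The chain rule is available, since for a.a.\ $t$ the function $U(t)$ belongs to $H^1$ and ranges in a compact subset of $\{\vr>0\}$.

i) We have $\nabla_U\EN\cdot\Div F=\Div((\EN+\vr^\gamma)u)$ and $\HH_\EN[\xi]=\vr|\xi^u|^2+\gamma\vr^\gamma(\xi^v)^2$. Use \eqref{R8} and \eqref{E5} with $\eta=\EN$. If $\gamma=1$, the first claim is the conservation of mass.

ii) For $\eta=\vr\Phi$ we have $\nabla_U\eta\cdot\Div F=\Div(\vr\Phi u)+\nabla_u\Phi\cdot\Grad\vr^\gamma$. With $e_j$ the coordinate vectors, it follows that
\[
-\int\nabla_U\eta\cdot\Div F=\sum_j\int\vr^\gamma\,\nabla_u^2\Phi[e_j,\partial_ju].
\]
The coefficient $\vr^\gamma\nabla_u^2\Phi=\vr^{\gamma-1}\nabla_u^2(\vr\Phi)$ is tame. By \eqref{E2} we may replace $\partial_ju$ by $\Xi_j^u$, with an error $\RR$. By \eqref{R2} and the Cauchy--Schwarz inequality,
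\[
2\sum_j\vr^\gamma\,\nabla_u^2\Phi[e_j,\Xi_j^u]\le\nu\HH_\eta[\Xi]+\nu^{-1}\vr^{2\gamma-1}\Delta_u\Phi .
\]
Now \eqref{E9} follows from \eqref{E5}.

iii) Here $-\int\nabla_U\eta\cdot\Div F=\int\vr^2\eta''\,u\cdot\Grad v$, and $\vr^2\eta''=\partial_v^2\eta-\partial_v\eta$ is tame. Use \eqref{E2}, \eqref{E5} and $2u\cdot\Xi^v\le\frac\nu2|\Xi^v|^2+\frac2\nu|u|^2$.
\end{proof}

\section{Global bounds}\label{GB}

Let $N$ and $\gamma$ be as in Theorem \ref{MT}.

\begin{Proposition}\label{Pglob}
There are $\alpha_0,\delta>0$, depending only on $N$ and $\gamma$, such that for $0<\alpha<\alpha_0$ and all sufficiently large $M$,
\[
\p(\tau_*<T)\le CM^{-2\delta},
\]
uniformly with respect to $\kappa\in(0,1]$ and to data satisfying \eqref{M2}.
\end{Proposition}

The proof occupies this section. We estimate in turn the sets on which the third, the second and the first term of \eqref{R3} exceed $\frac14$.

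\subsection{Choice of parameters}

Put $q=3$ if $N=3$, and $q=2+1/\gamma$ if $N=2$. Let
\[
n=\frac q{q-2}\ge3,\qquad d=\max\{0,(q-2)(\gamma-1)-1\},\qquad\delta=\frac{1-d}{12}.
\]
Thus $d=0$ if $N=2$, and $d=\max\{0,\gamma-2\}$ if $N=3$. The hypothesis on $\gamma$ says that $\delta>0$. With $c_*,b_*$ from Proposition \ref{Pdg}, fix an integer $s\ge3$ such that
\begin{equation}\label{B1}
3\delta s\,b_*\ge c_*+1 .
\end{equation}
Let $w=\log(15M/\vr)$, and note that $w\ge1$ for $\vr\le5M$. We shall apply Corollary \ref{Ceul} and \eqref{E3} only to the tame functions
\[
\EN,\quad\vr\Phi_M,\quad\vr\la u\ra^q,\quad w^s,\quad w^{s+1},\quad\vr^s,\quad\vr^{\gamma n/N'},\quad\vr^{sn/N'} .
\]
Let $c_1\ge0$ be the largest exponent $c$ in the resulting errors \eqref{E0}, \eqref{E8}--\eqref{E10}. It depends only on $N$ and $\gamma$. We set
\[
\ell=M^{-4(c_1+s)},\qquad\alpha_0=\frac{\delta}{8(c_1+s)}<\frac18 .
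\]
Then, for $\alpha<\alpha_0$ and $M$ large,
\begin{equation}\label{B2}
M^{c_1}\ell^{1/4}=M^{-s},\qquad1\le\nu^{-1}\le M^\delta .
\end{equation}

\subsection{Large velocities}

We have $\partial_t\Phi_M=-L\Phi_M$. By \eqref{R4} and \eqref{B2},
\[
\nu^{-1}\vr^{2\gamma-2}\Delta_u\Phi_M\le CM^{\delta+2\gamma-2+6}\Phi_M\le2L\Phi_M .
\]
So the time integral in \eqref{E9} is non-positive for $\Phi=\Phi_M$. Also $\vr_0\Phi_M(0,u_0)\le e^{-L/2}$. We apply \eqref{E9} at the times $t\wedge\tau_*$, integrate in $t$, and use Chebyshev's inequality to obtain
\begin{equation}\label{B3}
\E\int_0^{\tau_*}\big|\{\vr\Phi_M>\tfrac14\}\big|\dt\le CM^{-s}.
\end{equation}

\subsection{Small densities}

For $\eta=w^s$ we have $\vr^2\eta''=sw^{s-1}+s(s-1)w^{s-2}$, which is comparable to $w^{s-1}$. Since $|u|\le CLM^{-3}$ and $\nu^{-1}\le M$, inequality \eqref{E10} gives
\begin{equation}\label{B4}
\E\int_0^{\tau_*}\!\!\int w^{s-1}|\Xi^v|^2\dt\le CM(\log M)^s+CL^2M^{-4}\,\E\int_0^{\tau_*}\!\!\int w^{s-1}\dt .
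\end{equation}
As $\int\vr\ge1/D$ and $\vr\le5M$, the set $\{\vr\ge1/(2D)\}$ has measure at least $1/(10DM)$. On this set $w\le C\log M$. We compare the mean of $w^{s+1}$ over this set with its mean over $\TN$ by means of \eqref{E3}:
\[
\int w^{s+1}\le C(\log M)^{s+1}+CM\int w^s|\Xi^v|+M\RR .
\]
Here $CM\int w^s|\Xi^v|\le\frac12\int w^{s+1}+CM^2\int w^{s-1}|\Xi^v|^2$. By \eqref{B4} and H\"older's inequality, the finite quantity $I=\E\int_0^{\tau_*}\int w^{s+1}\dt$ satisfies
\[
I\le CM^3(\log M)^{s+1}+C(L/M)^2I^{\frac{s-1}{s+1}} .
\]
Hence $I\le C(L/M)^{s+1}$, and
\begin{equation}\label{B5}
\E\int_0^{\tau_*}\big|\{w>L/4\}\big|\dt\le CM^{-s}.
\end{equation}

\subsection{Large densities}

{\bf Step 1:} We claim that, for $a\in\{\gamma,s\}$,
\begin{equation}\label{B6}
\|\vr^a\|_{L^n}\le C+C\int\vr^a|\Xi^v|^2+\RR .
\end{equation}
Let $b=n/N'\ge1$. Then $0<2b-1\le n$, with equality if $N=3$. Applying \eqref{E3} to $\vr^{ab}$ and then H\"older's inequality, we get
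\[
\|\vr^a\|_{L^n}^b=\|\vr^{ab}\|_{L^{N'}}\le C\int\vr^{ab}(1+|\Xi^v|)+\RR\le C\|\vr^a\|_{L^n}^{b-\frac12}\Big(\int\vr^a(1+|\Xi^v|^2)\Big)^{\frac12}+\RR .
\]
Therefore $\|\vr^a\|_{L^n}\le C\int\vr^a(1+|\Xi^v|^2)+1+\RR$. Interpolation with the conserved mass gives $\int\vr^a\le\ep\|\vr^a\|_{L^n}+C(\ep)$ for any $\ep>0$, and \eqref{B6} follows. In particular, by \eqref{E8},
\begin{equation}\label{B7}
\E\int_0^{\tau_*}\|\vr^\gamma\|_{L^n}\dt\le C\nu^{-1}.
\end{equation}

\medskip
{\bf Step 2:} Consider the continuous adapted process $Z=\int\vr\la u\ra^q$, and let
\[
Z_*=M^{1-6\delta},\qquad\tau_0=\tau_*\wedge\inf\{t\ |\ Z(t)\ge Z_*\}.
\]
Note that $Z_*\ge M^{1/2}>Z(0)$ and $M^d/Z_*=M^{-6\delta}$. We have $1+q(\gamma-1)\le2\gamma+d$ and $\vr\le5M$. By H\"older's inequality, on $[0,\tau_*]$,
\begin{gather*}
\int\vr^{2\gamma-1}\la u\ra^{q-2}\le Z^{1-\frac2q}\Big(\int\vr^{1+q(\gamma-1)}\Big)^{\frac2q}\le CZ^{1-\frac2q}M^{\frac{2d}q}\Big(1+\int\vr^{2\gamma}\Big)^{\frac2q},\\
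\int\vr^{2\gamma}\le\|\vr^\gamma\|_{L^n}^{q/2}\Big(\int\vr^\gamma\Big)^{2-\frac q2}\le C\|\vr^\gamma\|_{L^n}^{q/2}.
\end{gather*}
Thus \eqref{E9} with $\Phi=\la u\ra^q$, combined with \eqref{B7}, gives
\[
\E Z(\tau_0)\le C+C\nu^{-2}Z_*^{1-2/q}M^{2d/q}.
\]
On $\{\tau_0<\tau_*\}$ we have $Z(\tau_0)=Z_*$. Since $q\le3$, we deduce from \eqref{B2} that
\begin{equation}\label{B8}
\p(\tau_0<\tau_*)\le CM^{-1/2}+CM^{2\delta}M^{-12\delta/q}\le CM^{-2\delta}.
\end{equation}

\medskip
{\bf Step 3:} As $\frac2q+\frac1n=1$, on $[0,\tau_0]$ we have
\[
\int\vr^s|u|^2\le Z^{2/q}\|\vr^{s-2/q}\|_{L^n}\le Z_*^{2/q}\|\vr^s\|_{L^n}^{1-\frac2{qs}} .
\]
By \eqref{B6} and \eqref{E10} with $\eta=\vr^s$, the finite quantity $I'=\E\int_0^{\tau_0}\|\vr^s\|_{L^n}\dt$ satisfies
\[
I'\le C\nu^{-1}+C\nu^{-2}Z_*^{2/q}(I')^{1-\frac2{qs}} .
\]
Hence $I'\le C(\nu^{-q}Z_*)^s\le CM^{(1-3\delta)s}$, and
\begin{equation}\label{B9}
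\E\int_0^{\tau_0}\big|\{\vr>M/4\}\big|\dt\le CM^{-3\delta s}.
\end{equation}

\subsection{Proof of Proposition \ref{Pglob}}

The last term in \eqref{R3} is less than $\frac14$. So $\zeta>1$ implies that $\vr>M/4$, or $w>L/4$, or $\vr\Phi_M>\frac14$. By \eqref{B3}, \eqref{B5} and \eqref{B9},
\[
\E\int_0^{\tau_0}|\{\zeta>1\}|\dt\le CM^{-3\delta s}.
\]
Proposition \ref{Pdg}, \eqref{B1} and \eqref{B8} now yield
\[
\p(\tau_*<T)\le\p(\tau_0<\tau_*)+\p(\tau_*\le\tau_0,\ \tau_*<T)\le CM^{-2\delta}+CM^{-1}.
\]
Since $2\delta<1$, the proof is complete. \qed

\section{Global solutions}\label{GS}

We now prove Theorem \ref{MT}, with $\alpha_0$ as in Proposition \ref{Pglob}. Denote the solution of \eqref{R7} by $U_M^\kappa$, and the associated time \eqref{G7} by $\tau_M^\kappa$. Constants $C_M$ may depend on $M$, but not on $\kappa$.

\subsection{The inviscid limit}

Let $U_M^\kappa$, $\widetilde U_M^{\kappa'}$ have data $U_0$, $\widetilde U_0$ satisfying \eqref{M2}. Their difference solves the equation of Lemma \ref{Lstab} with zero artificial viscosity and
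\[
f=F_M(t,U_M^\kappa)-F_M(t,\widetilde U_M^{\kappa'})-\kappa\Grad U_M^\kappa+\kappa'\Grad\widetilde U_M^{\kappa'} .
\]
Since $F_M$ is Lipschitz, $\Lambda$ can be taken constant. Using \eqref{G3} to bound the last two terms, we obtain
\begin{equation}\label{S1}
\E\int_0^T\|U_M^\kappa-\widetilde U_M^{\kappa'}\|^2\dt\le C_M\big(\kappa+\kappa'+\|U_0-\widetilde U_0\|_{H^{\alpha-1}}^2\big).
\end{equation}
In particular $U_M^\kappa$ converges in $L^2(\Omega\times(0,T)\times\TN)$, as $\kappa\to0$, to some $U_M^0$. By the equation and Doob's inequality, each Fourier coefficient converges in $L^2(\Omega;C[0,T])$. The functions $U_M^\kappa$ take values in the compact convex set $K_T$. Hence $U_M^0$ has an adapted, weakly continuous, $K_T$-valued version, which solves \eqref{R7} weakly with $\kappa=0$. The bounds \eqref{S1} and \eqref{G3} extend to zero viscosity.

Define $\tau_M^0$ by \eqref{G7}, and choose $\kappa_j\to0$ along which the convergence holds almost everywhere. Up to a null set, $\tau_M^0=T$ whenever $\tau_M^{\kappa_j}=T$ for infinitely many $j$. By Proposition \ref{Pglob} and Fatou's lemma,
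\begin{equation}\label{S2}
\p(\tau_M^\kappa<T)\le CM^{-2\delta}\qquad\mbox{for all }\kappa\in[0,1].
\end{equation}

\subsection{Existence, uniqueness and stability}

Fix $\kappa\in[0,1]$ and let $M$ run through the large integers. Each $U_M^\kappa$ is a bounded weak solution of \eqref{M1} up to $\tau_M^\kappa$. By Corollary \ref{Cuni}, any two of them agree up to the smaller of their stopping times. By \eqref{S2}, almost surely $\tau_M^\kappa=T$ for some $M$. We may therefore define
\[
U(t)=U_M^\kappa(t)\quad\mbox{on the event }\{t\le\tau_M^\kappa\}\in\mathfrak F_t .
\]
This process is adapted. It satisfies the weak formulation up to each $\tau_M^\kappa$, hence on $[0,T]$. On $\{\tau_M^\kappa=T\}$ it obeys \eqref{R4}, and $V\in L^2(0,T;H^r)$ by \eqref{G3}. The solutions obtained for $T=1,2,\dots$ are consistent, again by Corollary \ref{Cuni}. This proves a) and b) for all $\kappa\in[0,1]$.

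Let $U_n$ be the solutions in d). By \eqref{S1} and \eqref{S2}, for every $\ep>0$,
\[
\p\Big(\int_0^T\|U_n-U\|^2\dt>\ep\Big)\le CM^{-2\delta}+\frac{C_M}\ep\big(\kappa_n+\|U_{0,n}-U_0\|_{H^{\alpha-1}}^2\big).
\]
The embedding $L^2\subset H^{\alpha-1}$ is compact. Letting first $n\to\infty$ and then $M\to\infty$, we obtain d).

\subsection{The local energy inequality}

Fix $M$ and $\varphi\ge0$. For $\kappa>0$ write $U^\kappa=U_M^\kappa$, with coordinates $V^\kappa$. We have
\[
\nabla_U\EN\cdot\Div F_M=\Div\big((\EN+\vr^\gamma)u\big)-\sum_ja_j(t,V)\cdot\partial_jV,
\]
where the $a_j$ are smooth and vanish for $\zeta\le3$. Apply It\^o's formula to $\int\EN(U^\kappa)\varphi$ and discard the non-negative term $\kappa\int\varphi\,\HH_\EN[\Grad V^\kappa]$. The result is the inequality in c) for $U^\kappa$, with the additional terms
\[
\kappa\int_{t_1}^{t_2}\!\!\int\EN(U^\kappa)\Del\varphi\dt+\sum_j\int_{t_1}^{t_2}\!\!\int\varphi\,a_j(t,V^\kappa)\cdot\partial_jV^\kappa\dt
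\]
on its right-hand side. The first of them tends to zero with $\kappa$.

The functions $V^\kappa$ and $\varphi a_j(t,V^\kappa)$ converge in $L^2(\Omega\times(0,T);L^2)$ and are bounded in $L^2(\Omega\times(0,T);H^r)$. By \eqref{G6} they converge in $L^2(\Omega\times(0,T);H^{1/2})$. So the second term converges to the time integral of the duality between $\varphi a_j(t,V^0)\in H^{1/2}$ and $\partial_jV^0\in H^{-1/2}$, summed over $j$. On $\{\tau_M^0=T\}$ this limit vanishes, because there $a_j(t,V^0)=0$.

Along a subsequence, almost surely, all the time integrals, including the stochastic one, converge uniformly in $t_1,t_2$, and $\int\EN(U^\kappa(t))\varphi$ converges for $t=0$ and for a.a.\ $t$. Thus c) holds on $[0,T]$ on the event $\{\tau_M^0=T\}$. By \eqref{S2} these events exhaust $\Omega$ up to a null set. This completes the proof of Theorem \ref{MT}. \qed

\end{document}
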